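\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\DD{\mathbf{D}}
\def\im{\sqrt{-1}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\cB{\mathcal{B}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

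\title[Boundedness of Ricci-flat potentials]{Boundedness of Ricci-flat potentials on Calabi-Yau manifolds and in Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{32Q25, 32U40, 32G05, 14J28}
\keywords{Calabi-Yau manifold, Ricci-flat metric, family of K3 surfaces, nef class, closed positive current, cone conjecture}

\begin{abstract}
Let $M$ be a Calabi-Yau manifold. A conjecture of Tosatti and Filip--Tosatti predicts that the potentials of the Ricci-flat metrics on $M$ stay bounded as long as the K\"ahler class does, and that every nef class contains a closed positive current with bounded potentials. We show that the conjecture fails on a residual set of fibers of every K\"ahler family of K3 surfaces which is not locally trivial. On these fibers the potentials exceed any prescribed rate of growth, and the metrics converge to a current carried by a pluripolar set. We also prove the conjecture for real divisor classes, with continuous potentials, provided that $b_1(M)=0$, the cone conjecture holds and nef line bundles are semiample. This applies to all projective K3 surfaces and to projective hyperk\"ahler manifolds of $K3^{[n]}$ or Kummer type.
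\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Calabi-Yau manifold} we mean a connected compact K\"ahler manifold with trivial canonical bundle, and by a \emph{Calabi-Yau fibration} a proper holomorphic submersion $p:X\to Y$ with such fibers. Let $(M,\omega)$ be a Calabi-Yau manifold of dimension $n$. For $\beta\in H^{1,1}(M,\RR)$ let $\theta_\beta$ be the $\omega$-harmonic representative. If $\beta$ is a K\"ahler class, Yau's theorem provides a unique Ricci-flat form in it:
\begin{equation*}
\omega_\beta=\theta_\beta+dd^c\vp_\beta,
\qquad
\int_M\vp_\beta\,\omega_\beta^n=0 .
\end{equation*}
Here $dd^c=\im\partial\bar\partial$. The study of these metrics in families begins with Ko{\l}odziej's bound for $\vp_\beta$. It is locally uniform in the complex structure and in $\beta$, as long as $\beta$ stays away from the boundary of the K\"ahler cone. Tosatti and Filip--Tosatti conjectured that this restriction is unnecessary (see \cite{FT1,Tos2,Tos3}):
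\begin{itemize}
\item[(a)] the functions $\vp_\beta$ are uniformly bounded when $\beta$ runs over a bounded set of K\"ahler classes on $M$;
\item[(b)] every nef class on $M$ contains a closed positive current with bounded, or even continuous, potentials.
\end{itemize}
The bounded form of (b) follows from (a) by taking a weak limit.
\medskip

Our first theorem says that a nontrivial variation of the complex structure destroys both statements. Let $\DD$ be the unit disc. A subset is \emph{residual} if it contains a dense $G_\delta$ set.

\begin{theorem}\label{T:failure}
Let $p:X\to\DD$ be a smooth family of K3 surfaces which is not locally trivial, and let $\omega$ be a K\"ahler form on $X$. Let $\chi:(0,\infty)\to(0,\infty)$ be any function. Then for all $y$ in a residual subset of $\DD$, the fiber $X_y$ carries a nef class $\alpha\ne0$ with $\alpha^2=0$ and the following properties:
\begin{itemize}
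\item[(i)] $\alpha$ contains exactly one closed positive current $T=\theta_\alpha+dd^c\psi$, and all Lelong numbers of $T$ vanish;
\item[(ii)] $T$ has no mass outside the pluripolar set $\{\psi=-\infty\}$;
\item[(iii)] the Ricci-flat metrics in the classes $\alpha+\ve[\omega]$ converge weakly to $T$ as $\ve\to0$, and
\begin{equation*}
\limsup_{\ve\to0}\frac{\osc_{X_y}\vp_{\alpha+\ve[\omega]}}{\chi(\ve)}=\infty .
\end{equation*}
\end{itemize}
\end{theorem}

In particular the conjecture is false for some smooth quartic surfaces, and no weaker bound in terms of $\ve$ can replace it. The classes in Theorem \ref{T:failure} are transcendental. The second theorem shows that for divisor classes the conjecture is a consequence of two standard conjectures of birational geometry.

For projective $M$, let $N^1(M)\subset H^{1,1}(M,\RR)$ be the real span of the divisor classes, with a Euclidean norm $\abs{\cdot}$, and let $\Amp\subset\Nef\subset N^1(M)$ be the ample and nef cones. Consider the following conditions.
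\begin{itemize}
\item[(C)] There is a rational polyhedral cone $\Sigma\subset\Nef$ whose translates under $\Aut(M)$ cover $\Amp$.
\item[(S)] Every nef line bundle on $M$ is semiample.
\end{itemize}
Condition (C) is part of Morrison's cone conjecture \cite{Morrison}. We call $\alpha\in\Nef$ \emph{totally irrational} if there is no rational class $v\in\Nef\setminus\{0\}$ with $\alpha-v\in\Nef$. On a K3 surface this holds whenever $\alpha^2=0$ and the line $\RR\alpha$ is irrational.

\begin{theorem}\label{T:bound}
Let $M$ be a projective Calabi-Yau manifold with $b_1(M)=0$ which satisfies \textup{(C)} and \textup{(S)}. Then there is a constant $C$ such that the following holds.
\begin{itemize}
\item[(i)] $\sup_M\abs{\vp_\beta}\le C\abs\beta$ for all $\beta\in\Amp$.
\item[(ii)] Every $\alpha\in\Nef$ contains a closed positive current $T_\alpha=\theta_\alpha+dd^c\psi_\alpha$ with $\psi_\alpha$ continuous and $\osc_M\psi_\alpha\le C\abs\alpha$. The map $\alpha\mapsto T_\alpha$ commutes with $\Aut(M)$.
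\item[(iii)] If $\alpha$ is totally irrational, then $T_\alpha$ is the only closed positive current in $\alpha$. As $\beta\in\Amp$ tends to $\alpha$, the functions $\vp_\beta$ converge uniformly to $\psi_\alpha$ up to a constant, and $\diam(M,\omega_\beta)\to0$.
\end{itemize}
\end{theorem}

Both hypotheses are known for projective K3 surfaces \cite{Sterk,Huybrechts}, for projective hyperk\"ahler manifolds of $K3^{[n]}$ or generalized Kummer type \cite{MY,AV,Matsushita}, and for general Schoen threefolds \cite{GM,GLW}. In general they are open, and there Theorem \ref{T:bound} is conditional. When $H^{1,1}(M,\RR)=N^1(M)$, as for manifolds of dimension $n\ge3$ with holonomy $SU(n)$, it gives all of (a) and (b). The two behaviors can occur side by side in one family.

\begin{corollary}\label{C:mixed}
In Theorem \ref{T:failure}, suppose that all fibers have Picard number at least $19$. Then \textup{(a)} and \textup{(b)} hold on a dense set of fibers and fail on a residual set of fibers.
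\end{corollary}

We now recall earlier work. Schumacher \cite{Schumacher} proved that the fiberwise K\"ahler-Einstein form of a canonically polarized family is semi-positive. Braun, Choi and Schumacher \cite{BCS1,BCS2} took up the Calabi-Yau case. They studied the fiberwise Ricci-flat form and its direct image by means of uniform estimates and an elliptic equation for the geodesic curvature. Cao, Guenancia and P\u aun \cite{CGP} showed, using a nef class on a K3 surface, that this form need not be semi-positive. In Section \ref{S:fibrations} we bound its failure to be semi-positive by a quantity which tends to zero at totally irrational classes.

As for (a), a bound is known along rays ending at a class with a smooth semi-positive representative \cite{EGZ,DP}. Nef and big classes are the subject of the transcendental base-point-free theorem of Hacon and Xie \cite{HX}. For a general nef class one can only compare $\vp_\beta$ with the envelope of minimal singularities \cite{BEGZ,GPTW}; see \cite{CRW} for a recent use of this in families. Nef classes without bounded potentials are known on ruled surfaces \cite{DPS}, where they have positive Lelong numbers. On K3 surfaces, Cantat \cite{Cantat} constructed currents with continuous potentials in the eigenclasses of automorphisms, and Filip and Tosatti \cite{FT1} observed that they need not be smooth. The closest result to Theorem \ref{T:bound} is due to Filip and Tosatti \cite{FT2}. They construct equivariant currents with continuous potentials on the boundary of the ample cone of a projective K3 surface with Picard number at least three and no $(-2)$-curves. Uniqueness of the current in irrational classes on hyperk\"ahler manifolds is studied by Sibony, Soldatenkov and Verbitsky \cite{SSV}.
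\medskip

The proof of Theorem \ref{T:failure} is a category argument of the kind used for Liouville numbers. On a dense set of fibers there appears a $(-2)$-curve on which a suitable class of square zero is negative. On nearby fibers the curve is gone, but the potentials remain very negative close to its former position. The flop of the curve shows that almost all the mass of the current lies there as well.

For Theorem \ref{T:bound} we move a class into a fundamental domain by automorphisms and add up the changes of potential, an idea used in \cite{Cantat,FT2}. Those papers depend on hyperbolic geometry. Here we choose semi-positive representatives which match on the faces of the domain. The change of potential in one step is then at most a constant times the decrease of the degree, and the sum telescopes.

\section{Preliminaries}

The letter $C$ denotes a constant which may change from line to line, except when it is the name of a curve.

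\subsection{Geodesic curvatures and uniform estimates}

Let $p:X\to\DD$ be a Calabi-Yau fibration and let $s$ be the coordinate on $\DD$. Let $\tau$ be a real $(1,1)$-form on $X$ which is positive on the fibers. The \emph{horizontal lift} $v_\tau$ is the lift of $\partial/\partial s$ that is $\tau$-orthogonal to the fibers, and the \emph{geodesic curvature} is $c(\tau)=\langle v_\tau,v_\tau\rangle_\tau$. At each point, $\tau\ge0$ if and only if $c(\tau)\ge0$. The sign of $p_*\tau^{n+1}$ at $y$ is the sign of $\int_{X_y}c(\tau)\tau^n$. Let $\Theta=\im\,\Theta_{s\bar s}\,ds\wedge d\bar s$ be the curvature of the $L^2$ metric on $p_*K_{X/\DD}$. From \cite{BCS1} we need only the following equation.

\begin{theorem}[{\cite[Sections 4 and 5]{BCS1}}]\label{T:PDE}
If $\tau$ is closed and Ricci-flat on every fiber, then on each fiber
\begin{equation*}
-\Delta_\tau c(\tau)=\abs{\bar\partial v_\tau}_\tau^2-\Theta_{s\bar s}.
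\end{equation*}
\end{theorem}

On a Calabi-Yau manifold $M$, let $\mu$ be the probability measure proportional to $\Omega\wedge\bar\Omega$, where $\Omega$ trivializes $K_M$. It is invariant under $\Aut(M)$, and $\omega_\beta^n=(\beta^n)\mu$. We use three known estimates.

\begin{theorem}\label{T:estimates}
Let $(M,\omega)$ be a Calabi-Yau manifold and $\beta$ a K\"ahler class.
\begin{itemize}
\item[1.] \textup{(\cite{EGZ,DP}, \cite[Theorem A]{DGG})} If $\eta\in\beta$ is a smooth form with $0\le\eta\le A\omega$ and $\omega_\beta=\eta+dd^cu$, then $\osc_Mu\le C(M,\omega,A)$.
\item[2.] \textup{(\cite[Theorem 3.1]{Tos1})} $\diam(M,\omega_\beta)^2\le C(M,\omega)\;\beta\cdot[\omega]^{n-1}$.
\item[3.] \textup{(\cite[Theorem 3.2]{BM})} The Green kernel $\mathcal G$ of $-\Delta_{\omega_\beta}$ with respect to $\mu$, normalized by $\int_M\mathcal G(x,\cdot)\,d\mu=0$, satisfies $\mathcal G\ge-C(n)\diam(M,\omega_\beta)^2$.
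\end{itemize}
\end{theorem}

\subsection{Quasi-plurisubharmonic functions in families}

An \emph{admissible chart} of a smooth family $p:X\to\DD$ is a product chart $(z,s)$ in which $p(z,s)=s$.

\begin{lemma}\label{L:compact}
Let $p:X\to\DD$ be a smooth family of connected compact complex $n$-folds, let $\omega$ be a hermitian form on $X$, and let $y_j\to y$ in $\DD$. Let $\theta_j$ be closed real $(1,1)$-forms on $X_{y_j}$ converging smoothly to $\theta$ on $X_y$, and let $\psi_j$ be $\theta_j$-psh with $\sup\psi_j=0$. After passing to a subsequence, there is a $\theta$-psh function $\psi$ with $\sup\psi=0$ such that:
\begin{itemize}
\item[(i)] $\psi_j\to\psi$ in $L^1_{\rm loc}$ in admissible charts;
\item[(ii)] $\limsup\psi_j(x_j)\le\psi(x)$ whenever $x_j\in X_{y_j}$ and $x_j\to x$;
\item[(iii)] for every closed set $K\subset X$,
\begin{equation*}
\limsup\int_{K\cap X_{y_j}}(\theta_j+dd^c\psi_j)\wedge\omega^{n-1}
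\le\int_{K\cap X_y}(\theta+dd^c\psi)\wedge\omega^{n-1}.
\end{equation*}
\end{itemize}
\end{lemma}

\begin{proof}
Cover $X_y$ by finitely many admissible charts. In each of them $\psi_j+A\abs z^2$ is psh on a fixed ball and bounded above, for a fixed $A$. Along a subsequence it either converges in $L^1_{\rm loc}$ or tends to $-\infty$ locally uniformly. The second alternative passes from a chart to every chart overlapping it. It is impossible near a limit of maximum points, so it never occurs. The transition maps converge, so the local limits glue to a $\theta$-psh function $\psi\le0$. The sub-mean value inequality gives (ii), and (ii) at maximum points gives $\sup\psi=0$. Finally, the positive measures in (iii) converge weakly on $X$.
\end{proof}

\subsection{Families of K3 surfaces}\label{SS:K3}

We refer to \cite{Huybrechts} for the following facts. The lattice $\Lambda=H^2(S,\ZZ)$ of a K3 surface $S$ is even and unimodular of signature $(3,19)$. A \emph{root} is a class $\delta\in\Lambda$ with $\delta^2=-2$. A root of type $(1,1)$ is effective up to sign. An irreducible curve either is smooth and rational with $C^2=-2$, or has $C^2\ge0$. A class in the positive cone of $H^{1,1}(S,\RR)$ is K\"ahler if and only if it is positive on all $(-2)$-curves.

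For a family $p:X\to\DD$ of K3 surfaces we identify all the groups $H^2(X_y,\ZZ)$ with $\Lambda$. The classes $\sigma(y)\in\Lambda_\CC$ of a holomorphic family of nonzero $2$-forms depend holomorphically on $y$. If the line $\CC\sigma(y)$ is constant, the family is locally trivial.

A $(-2)$-curve $C\subset X_y$ with $\sigma'(y)\cdot C\ne0$ does not deform to first order. Its normal bundle in $X$ is therefore $\cO(-1)^{\oplus2}$, and it can be flopped.

\begin{theorem}[\cite{Atiyah,BR}]\label{T:flop}
For such a curve there are a smooth family $X^+\to\DD$ with $X_y^+=X_y$ and an isomorphism $X\setminus C\simeq X^+\setminus C$ over $\DD$ which is the identity on $X_y\setminus C$. For $y'\ne y$, the composition
\begin{equation*}
H^2(X_y)\simeq H^2(X_{y'})\simeq H^2(X^+_{y'})\simeq H^2(X^+_y)
\end{equation*}
is the reflection $r_C(a)=a+(a\cdot C)C$.
\end{theorem}

\section{Approximation of nef classes by semi-positive forms}\label{S:reduction}

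In this section $M$ is as in Theorem \ref{T:bound}. The group $G=\Aut(M)$ acts on classes and currents by push-forward. Fix an integral ample class $h$. Changing $\omega$ changes $\theta_\beta$ by $dd^c$ of a smooth function which is linear in $\beta$, so we may take $\omega=\omega_h$. Put
\begin{equation*}
\ell(\beta)=\beta\cdot h^{n-1},
\qquad
m(\beta)=\inf_{g\in G}\ell(g\beta)\quad(\beta\in\Nef).
\end{equation*}
On $\Nef$ the degree $\ell$ is comparable to $\abs{\cdot}$. The function $m$ is nonnegative, $G$-invariant and upper semicontinuous, and it does not decrease when a nef class is added. The linear forms $\ell\circ g$ are integral and nonnegative on $\Nef$. Hence:
\begin{itemize}
\item[(F)] if $K\subset\Amp$ is compact and $c>0$, only finitely many of the forms $\ell\circ g$ take a value $\le c$ on $K$.
\end{itemize}

\subsection{The Dirichlet domain}

Consider the closed convex cone
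\begin{equation*}
\Pi=\{\beta\in\Nef:\ell(\beta)\le\ell(g\beta)\text{ for all }g\in G\}.
\end{equation*}
By (F), every ample class has a translate in $\Pi$. The next lemma is a special case of results of Looijenga \cite{Looijenga}; we include a proof.

\begin{lemma}\label{L:polyhedral}
The cone $\Pi$ is rational polyhedral and has interior points. For every $g\in G$, the set $\Pi\cap g^{-1}\Pi$ is a face of $\Pi$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_r$ be integral generators of $\Sigma$. By Dickson's lemma, the set of vectors $(\ell(gv_i))_i\in\NN^r$ has finitely many minimal elements. Hence there are $g_1,\dots,g_k\in G$ with $m=\min_j\ell\circ g_j$ on $\Sigma$. The cones
\begin{equation*}
\Sigma_j=\{\beta\in\Sigma:\ell(g_j\beta)=m(\beta)\}
\end{equation*}
are rational polyhedral and cover $\Sigma$, and $g_j\Sigma_j\subset\Pi$. Countably many translates of $\Sigma$ cover $\Amp$, so $\Sigma$, and therefore $\Pi$, has interior points.

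Let $\Gamma$ be the group of linear maps of $N^1(M)$ induced by those $g$ for which $\ell\circ g=\ell$. It preserves $\Pi$. It is finite, because it preserves a lattice and the compact convex body $\Nef\cap\{\ell\le1\}$. An interior point $\beta$ of $\Pi$ is ample, so $g\beta\in\Sigma_j$ for some $g$ and $j$. The form $\ell\circ(g_jg)-\ell$ is nonnegative on $\Pi$ and vanishes at $\beta$, so it is zero. Thus $\beta\in\Gamma g_j\Sigma_j$. It follows that the convex cone $\Pi$ is the union of the finitely many rational polyhedral cones $\gamma g_j\Sigma_j$, $\gamma\in\Gamma$.

Finally, $\Pi\cap g^{-1}\Pi$ is the zero set in $\Pi$ of the form $\ell\circ g-\ell$, which is nonnegative on $\Pi$.
\end{proof}

Let $\pi:N^1(M)\to\Pi$ be the nearest point projection. It is $1$-Lipschitz. The following estimate is a variant of Hoffman's error bound \cite{Hoffman}.

\begin{lemma}\label{L:step}
There are a finite set $S\subset G$ and a constant $C$ with the following property. For every $\beta\in\Nef\setminus\Pi$ there is $f\in S$ such that
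\begin{equation*}
f\pi(\beta)\in\Pi
\qquad\text{and}\qquad
\abs{\beta-\pi(\beta)}\le C\bigl(\ell(\beta)-\ell(f\beta)\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Let $F$ be a facet of $\Pi$ with inner unit normal $\nu$, and suppose that $\langle\nu,\cdot\rangle$ takes a negative value on $\Nef$. Then the hyperplane $\nu^\perp$ contains an ample class. Adding a small multiple of it to a relative interior point of $F$, we get an ample class $x$ in the relative interior of $F$. By (F), near $x$ the cone $\Pi$ is cut out by finitely many inequalities $\ell\circ g-\ell\ge0$. So there is $f\in G$ such that $\ell\circ f-\ell$ is a positive multiple of $\langle\nu,\cdot\rangle$. In particular $fF\subset\Pi$. Let $S$ consist of one such $f$ for each such facet.

Now let $\beta\in\Nef\setminus\Pi$ and $x=\pi(\beta)$. Then $x-\beta=\sum t_i\nu_i$, where $t_i\ge0$ and the $\nu_i$ are inner normals of facets containing $x$. By Carath\'eodory's theorem we may take the $\nu_i$ linearly independent, and then $\sum t_i\le C\abs{x-\beta}$. Since
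\begin{equation*}
\abs{x-\beta}^2=\sum t_i\langle\nu_i,x-\beta\rangle=-\sum t_i\langle\nu_i,\beta\rangle,
\end{equation*}
some $i$ satisfies $-\langle\nu_i,\beta\rangle\ge\abs{x-\beta}/C$. The corresponding facet is of the kind considered above, and its element $f\in S$ has both properties.
\end{proof}

\subsection{Invariant semi-positive forms}

\begin{lemma}\label{L:invariant}
Every integral class $b\in\Nef$ contains a smooth semi-positive form which is invariant under the stabilizer $G_b$.
\end{lemma}

\begin{proof}
Since $b_1(M)=0$, the numerically trivial line bundles form a finite group. By (S) there are $k\ge1$ and a globally generated line bundle $L$ of class $kb$ such that $g^*L\simeq L$ for all $g\in G_b$. Fix a smooth hermitian metric on $L$ and put
\begin{equation*}
I(u)=\int_M\log\abs u\,d\mu,\qquad 0\ne u\in H^0(M,L).
\end{equation*}
The functions $\log\abs u$ are uniformly quasi-psh, so $I(u)=\log\sup_M\abs u+O(1)$. A lift $\tilde g$ of $g\in G_b$ to $L$ multiplies the metric by a smooth function, and $g$ preserves $\mu$. Therefore $I(\tilde gu)-I(u)$ does not depend on $u$, and it vanishes after $\tilde g$ is multiplied by a constant. The lifts preserving $I$ act on $H^0(M,L)$ as a bounded group, so they preserve a hermitian inner product. The associated Fubini-Study form, pulled back to $M$ and rescaled to lie in $b$, is invariant under $G_b$.
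\end{proof}

Let $\cB$ be the Banach space of currents $\theta_\beta+dd^cu$ with $\beta\in N^1(M)$ and $u\in C^0(M,\RR)$, with the norm
\begin{equation*}
\norm{\theta_\beta+dd^cu}=\abs\beta+\osc_Mu .
\end{equation*}
The positive currents form a closed subset. Each $g\in G$ acts on $\cB$ as a bounded operator. On the subspace of \emph{exact} currents, where $\beta=0$, it acts as an isometry.

\begin{proposition}\label{P:section}
There is a positively homogeneous Lipschitz map $\eta:\Pi\to\cB$ such that:
\begin{itemize}
\item[(i)] $\eta(\beta)$ is a smooth form in the class $\beta$, and $0\le\eta(\beta)\le C\ell(\beta)\omega$;
\item[(ii)] $g\eta(\beta)=\eta(g\beta)$ whenever $g\in G$ and $\beta,g\beta\in\Pi$.
\end{itemize}
\end{proposition}

\begin{proof}
For a nonzero face $F$ of $\Pi$, including $\Pi$ itself, let $b_F$ be the sum of the primitive generators of its extremal rays. In each $G$-orbit meeting the finite set $\{b_F\}$, choose one class, apply Lemma \ref{L:invariant} to it, and transport the resulting form along the orbit. This defines semi-positive forms $\eta(b_F)$ such that $g\eta(b_F)=\eta(b_{F'})$ whenever $gb_F=b_{F'}$.

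The cones spanned by $b_{F_1},\dots,b_{F_k}$, for the chains of faces $F_1\subsetneq\dots\subsetneq F_k$, form the barycentric subdivision of $\Pi$. Extend $\eta$ linearly to each of these simplicial cones. The result is piecewise linear, hence Lipschitz, and it satisfies (i). By Lemma \ref{L:polyhedral}, $g$ maps the face $\Pi\cap g^{-1}\Pi$ onto the face $g\Pi\cap\Pi$. It maps chains to chains and $b_F$ to $b_{gF}$, which gives (ii).
\end{proof}

We extend $\eta$ in two ways. For $\beta\in\Amp$ put $\eta(\beta)=g^{-1}\eta(g\beta)$, where $g\beta\in\Pi$. By (ii) this is a well-defined semi-positive form, equivariant in $\beta$. For $\beta\in N^1(M)$ put
\begin{equation*}
\tilde\eta(\beta)=\eta(\pi(\beta))+\theta_{\beta-\pi(\beta)} .
\end{equation*}
This form lies in $\beta$. The map $\tilde\eta$ is Lipschitz and equals $\eta$ on $\Pi$, but it need not be positive or equivariant. The key estimate compares the two extensions.

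\begin{proposition}\label{P:key}
There is a constant $C$ such that for all $\beta\in\Amp$ and $g\in G$,
\begin{equation}\label{E:key}
\norm{\eta(\beta)-g^{-1}\tilde\eta(g\beta)}\le C\bigl(\ell(g\beta)-m(\beta)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The current on the left is exact, so we may apply $g$ to it without changing its norm. Replacing $\beta$ by $g\beta$, we may assume $g=1$.

Suppose that $\beta\notin\Pi$. Let $x=\pi(\beta)$ and take $f\in S$ from Lemma \ref{L:step}. Both $x$ and $fx$ lie in $\Pi$, so $\tilde\eta(fx)=f\tilde\eta(x)$. Since $S$ is finite and $\tilde\eta$ is Lipschitz,
\begin{equation}\label{E:step}
\begin{aligned}
\norm{\tilde\eta(f\beta)-f\tilde\eta(\beta)}
&\le\norm{\tilde\eta(f\beta)-\tilde\eta(fx)}+\norm{f\bigl(\tilde\eta(x)-\tilde\eta(\beta)\bigr)}\\
&\le C\abs{\beta-x}\le C\bigl(\ell(\beta)-\ell(f\beta)\bigr).
\end{aligned}
\end{equation}
Repeat this step to obtain $\beta_0=\beta$ and $\beta_{i+1}=f_i\beta_i$. The degrees $\ell(\beta_i)$ decrease strictly, so by (F) the process ends at some $\beta_k\in\Pi$. Then $\ell(\beta_k)=m(\beta)$.

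Put $g_0=1$ and $g_{i+1}=f_ig_i$. The current
\begin{equation*}
g_{i+1}^{-1}\tilde\eta(\beta_{i+1})-g_i^{-1}\tilde\eta(\beta_i)
=g_{i+1}^{-1}\bigl(\tilde\eta(\beta_{i+1})-f_i\tilde\eta(\beta_i)\bigr)
\end{equation*}
is exact. By \eqref{E:step} its norm is at most $C(\ell(\beta_i)-\ell(\beta_{i+1}))$, however large $g_{i+1}$ is. Summing over $i$ gives \eqref{E:key}, because $g_k^{-1}\tilde\eta(\beta_k)=\eta(\beta)$.
\end{proof}

\section{Ricci-flat metrics on Calabi-Yau manifolds and fibrations}\label{S:fibrations}

We keep the notation of Section \ref{S:reduction}. For $\beta\in\Amp$ we have
\begin{equation}\label{E:ricci}
\norm{\omega_\beta-\eta(\beta)}\le Cm(\beta)
\qquad\text{and}\qquad
\diam(M,\omega_\beta)^2\le Cm(\beta).
\end{equation}
Indeed, all the quantities in \eqref{E:ricci} are $G$-invariant and homogeneous of degree one. So we may assume $\beta\in\Pi$ and $\ell(\beta)=1$, and then Theorem \ref{T:estimates} applies by Proposition \ref{P:section}(i).

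\begin{proof}[Proof of Theorem \ref{T:bound}]
(i) We have $\norm{\tilde\eta(\beta)}\le C\abs\beta$. By \eqref{E:key} with $g=1$ and by \eqref{E:ricci}, the norms $\norm{\eta(\beta)}$ and $\norm{\omega_\beta}$ are also at most $C\abs\beta$. Since $\vp_\beta$ has mean zero, (i) follows.

(ii) Let $\alpha\in\Nef$, and consider sequences of ample classes with
\begin{equation}\label{E:admissible}
\beta_j\to\alpha,\qquad\liminf m(\beta_j)\ge m(\alpha).
\end{equation}
An example is $\beta_j=\alpha+h/j$. Given $\delta>0$, choose $g$ with $\ell(g\alpha)<m(\alpha)+\delta$. The map $\beta\mapsto g^{-1}\tilde\eta(g\beta)$ is continuous, so \eqref{E:key} gives
\begin{equation*}
\limsup_{j\to\infty}\norm{\eta(\beta_j)-g^{-1}\tilde\eta(g\alpha)}\le C\delta .
\end{equation*}
Thus $\eta(\beta_j)$ converges in $\cB$, and the limit $T_\alpha$ is the same for all sequences satisfying \eqref{E:admissible}. It is a positive current in $\alpha$ with $\norm{T_\alpha}\le C\abs\alpha$. Since $G$ preserves condition \eqref{E:admissible}, we have $T_{g\alpha}=gT_\alpha$.

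(iii) We first show that $m(\alpha)=0$. Write a class $x\in\Pi$ as a nonnegative combination of the primitive generators of $\Pi$. One coefficient is at least $c\,\ell(x)$, for a fixed $c>0$. Hence for every ample $\beta$ there is an integral class $v\in\Nef\setminus\{0\}$ such that $\beta-c\,m(\beta)v$ is nef. Suppose that $m(\alpha)>0$, and apply this to $\beta_j=\alpha+h/j$. We obtain classes $v_j$ such that $\beta_j-c\,m(\alpha)v_j$ is nef. Their degrees are bounded, so one class $v$ occurs infinitely often. Then $\alpha-c\,m(\alpha)v$ is nef, and $\alpha$ is not totally irrational.

So $m(\alpha)=0$. Every sequence of ample classes $\beta_j\to\alpha$ now satisfies \eqref{E:admissible}, and $m(\beta_j)\to0$ by upper semicontinuity. By \eqref{E:ricci}, $\omega_{\beta_j}\to T_\alpha$ in $\cB$ and the diameters tend to zero.

Uniqueness follows by the contraction argument of \cite{Cantat,SSV}. Let $T_1,T_2$ be closed positive currents in $\alpha$, and write $T_1-T_2=dd^cu$ with $\int_Mu\,d\mu=0$. The measure $\Delta_\omega u$ has total variation at most $C\ell(\alpha)$, so $\norm u_{L^1(\mu)}\le C\ell(\alpha)$. The left side does not change when $T_i$ is replaced by $gT_i$. Hence $\norm u_{L^1(\mu)}\le Cm(\alpha)=0$.
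\end{proof}

The function $m$ also controls the fiberwise Ricci-flat form of any family containing $M$. The use of the Green kernel below is taken from \cite{BCS2}.

\begin{proposition}\label{P:curvature}
Let $p:X\to\DD$ be a Calabi-Yau fibration with $X_0=M$. Let $\tau$ be a closed real $(1,1)$-form on $X$ which is a Ricci-flat K\"ahler form on every fiber, with $[\tau|_{X_0}]=\beta\in\Amp$. Then on $X_0$,
\begin{equation*}
c(\tau)\ge\int_{X_0}c(\tau)\,d\mu-Cm(\beta)\Theta_{s\bar s},
\end{equation*}
where $C$ depends only on $(M,h)$. If $p_*\tau^{n+1}\ge0$ at $0$, then $\tau+Cm(\beta)\,p^*\Theta$ is semi-positive at all points of $X_0$.
\end{proposition}

\begin{proof}
Integrating the equation of Theorem \ref{T:PDE} gives $\int\abs{\bar\partial v_\tau}^2d\mu=\Theta_{s\bar s}$. By Green's formula and Theorem \ref{T:estimates},
\begin{equation*}
c(\tau)(x)-\int c(\tau)\,d\mu
=\int\mathcal G(x,\cdot)\abs{\bar\partial v_\tau}^2d\mu
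\ge-C\diam(M,\omega_\beta)^2\,\Theta_{s\bar s}.
\end{equation*}
Now use \eqref{E:ricci}.
\end{proof}

In particular the correction term $Cm(\beta)\,p^*\Theta$ tends to zero when $\beta$ approaches a totally irrational class.

\section{Proof of Theorem \ref{T:failure}}\label{S:proof}

Let $p:X\to\DD$ and $\omega$ be as in the theorem, and let $h=[\omega]\in\Lambda_\RR$. Rescaling $\omega$ and changing $\chi$, we may assume $h^2=1$. We have $\sigma(y)\cdot h=0$ for all $y$. Put
\begin{equation*}
\Lambda_0=\{r\in\Lambda:r\cdot\sigma\equiv0\},
\qquad
R=\{r\in\Lambda_0:r^2=-2,\ r\cdot h>0\}.
\end{equation*}
For $y$ outside a countable set, $\Pic(X_y)=\Lambda_0$. Consider
\begin{equation*}
\cZ=\{(y,\alpha)\in\DD\times\Lambda_\RR:\ \alpha\cdot\sigma(y)=0,\ \alpha^2=0,\ \alpha\cdot h=1\}.
\end{equation*}
The points of its fiber $\cZ_y$ are the classes $h+e$, where $e\in H^{1,1}(X_y,\RR)$, $e\cdot h=0$ and $e^2=-1$. So $\cZ$ is a sphere bundle over $\DD$. We work in the subset
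\begin{equation*}
\cZ^+=\Bigl\{(y,\alpha)\in\cZ:\ \alpha\cdot\sigma'(y)\ne0,\ \ \inf_{r\in R}\frac{\alpha\cdot r}{h\cdot r}>0\Bigr\},
\end{equation*}
where the second condition is void if $R$ is empty.

\begin{lemma}\label{L:open}
The set $\cZ^+$ is open in $\cZ$, and $\cZ_y^+\ne\emptyset$ for $y$ outside a discrete set. If $(y,\alpha)\in\cZ^+$ and $\Pic(X_y)=\Lambda_0$, then $\alpha$ is nef and $\alpha\cdot C>0$ for every curve $C\subset X_y$.
\end{lemma}

\begin{proof}
The quadratic form $2(a\cdot h)^2-a^2$ is positive definite on $H^{1,1}(X_0,\RR)$, and it takes the value $2(r\cdot h)^2+2$ on $r\in R$. So only finitely many $r\in R$ have $r\cdot h\le1$, and the classes $r/(h\cdot r)$ are bounded. The infimum is therefore continuous in $\alpha$, and $\cZ^+$ is open.

Since the family is not locally trivial, $\sigma'(y)\notin\CC\sigma(y)$ outside a discrete set. For such $y$ write $\sigma'(y)=a\sigma(y)+w$, where $w\ne0$ is of type $(1,1)$. The class $w$ is orthogonal to $h$ and to $\Lambda_0$. Let $e$ be a multiple of the real or imaginary part of $w$ with $e^2=-1$. Then $\alpha=h+e$ satisfies $\alpha\cdot\sigma'(y)=e\cdot w\ne0$, and $\alpha\cdot r=h\cdot r$ for $r\in R$.

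For the last claim, $\alpha$ is positive on all $(-2)$-curves, so $\alpha+\ve h$ is K\"ahler for $\ve>0$. If an irreducible curve has $C^2\ge0$ and $\alpha\cdot C=0$, then $\alpha\in\RR C$ by the Hodge index theorem. This gives $\alpha\cdot\sigma'(y)=0$, which is excluded.
\end{proof}

Call $(y,\alpha)\in\cZ^+$ \emph{$N$-special} if $X_y$ contains a $(-2)$-curve $C$ with
\begin{equation}\label{E:special}
\alpha\cdot C<0,\qquad\sigma'(y)\cdot C\ne0,\qquad h\cdot r_C(\alpha)<\frac1N .
\end{equation}
The following proposition is proved in Section \ref{S:curves}.

\begin{proposition}\label{P:dense}
For every $N\ge1$, the $N$-special points are dense in $\cZ^+$.
\end{proposition}

For $z=(y,\alpha)\in\cZ$ let $\theta_z$ be the harmonic representative of $\alpha$ on $(X_y,\omega|_{X_y})$. It depends continuously on $z$ in the smooth topology. For $\ve\ge0$ let $\cP(z,\ve)$ be the set of $(\theta_z+\ve\omega)$-psh functions on $X_y$ with supremum zero. For $\psi\in\cP(z,0)$ put $T_\psi=\theta_z+dd^c\psi$. We shall use the following observation: if $C\subset X_y$ is a smooth curve, then
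\begin{equation}\label{E:pole}
(\alpha+\ve h)\cdot C<0\quad\Longrightarrow\quad\psi|_C\equiv-\infty\ \text{ for all }\psi\in\cP(z,\ve).
\end{equation}
Otherwise $\psi|_C$ would define a positive measure on $C$ of negative total mass.

Let $\cO_N$ be the set of $z=(y,\alpha)\in\cZ^+$ for which there is an open set $U\subset X$ such that every $\psi\in\cP(z,0)$ satisfies
\begin{equation}\label{E:ON}
\psi<-N\ \text{ on }\ \overline U\cap X_y
\qquad\text{and}\qquad
\int_{X_y\setminus U}T_\psi\wedge\omega<\frac1N .
\end{equation}
Let $\cO_N'$ be the set of $z\in\cZ^+$ for which there is $\ve\in(0,1/N)$ such that every $\psi\in\cP(z,\ve)$ satisfies $\inf\psi<-N\chi(\ve)$.

\begin{lemma}\label{L:baire}
The sets $\cO_N$ and $\cO_N'$ are open and dense in $\cZ^+$.
\end{lemma}

\begin{proof}
Let $z\in\cO_N$, with the set $U$. If $z_j\to z$ and $\psi_j\in\cP(z_j,0)$ violate one of the inequalities \eqref{E:ON} for this $U$, then by Lemma \ref{L:compact} a limit $\psi\in\cP(z,0)$ violates it too. So $\cO_N$ is open. A fixed lower bound $\psi_j\ge-N\chi(\ve)$ also passes to the limit, so $\cO_N'$ is open.

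Now let $z=(y,\alpha)$ be $N$-special, with the curve $C$. By \eqref{E:pole}, applied with a small $\ve>0$, we have $z\in\cO_N'$. It remains to show that $z$ lies in the closure of $\cO_N$.

There is a neighborhood $U$ of $C$ in $X$ such that the first inequality in \eqref{E:ON} holds for all $z'$ near $z$ and all $\psi\in\cP(z',0)$. If not, we could find $z_j\to z$, functions $\psi_j\in\cP(z_j,0)$ and points $x_j\to x\in C$ with $\psi_j(x_j)\ge-N$. A limit $\psi$ would satisfy $\psi(x)\ge-N$, contrary to \eqref{E:pole}.

We claim that the second inequality holds for this $U$ at all $z'=(y',\alpha')$ near $z$ with $y'\ne y$. Suppose not. Then there are $z_j=(y_j,\alpha_j)\to z$ with $y_j\ne y$, and closed positive currents $T_j\in\alpha_j$ on $X_{y_j}$, whose mass outside $U$ is at least $1/N$. By Lemma \ref{L:compact}, a subsequence converges to a closed positive current $T$ on $X_y$ with
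\begin{equation}\label{E:outside}
\int_{X_y\setminus C}T\wedge\omega\ge\frac1N .
\end{equation}
Let $X^+\to\DD$ be the flop of $C$ from Theorem \ref{T:flop}. We may regard $T_j$ as a current on $X^+_{y_j}$. In the family $X^+$ its class converges to $r_C(\alpha)$. Choose a smooth family of K\"ahler metrics on the fibers of $X^+$ near $y$, and apply Lemma \ref{L:compact} with the harmonic representatives of these classes. A further subsequence converges to a closed positive current $T^+$ on $X^+_y=X_y$, of class $r_C(\alpha)$. The two families agree away from $C$, so $T^+=T$ on $X_y\setminus C$. Hence
\begin{equation*}
\int_{X_y\setminus C}T\wedge\omega\le\int_{X_y}T^+\wedge\omega=h\cdot r_C(\alpha)<\frac1N,
\end{equation*}
which contradicts \eqref{E:outside}. This proves the claim, and Proposition \ref{P:dense} gives the density of both sets.
\end{proof}

We can now finish the proof. The complement of $\bigcap_N(\cO_N\cap\cO_N')$ in $\cZ^+$ is meager. By the Kuratowski--Ulam theorem \cite{Oxtoby}, its intersection with $\cZ_y$ is meager in $\cZ_y$ for a residual set of $y$. We remove from this set the countably many $y$ for which $\Pic(X_y)\ne\Lambda_0$ or $\cZ_y^+=\emptyset$. For each remaining $y$ we can choose
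\begin{equation*}
z=(y,\alpha)\in\bigcap_N(\cO_N\cap\cO_N').
\end{equation*}
By Lemma \ref{L:open} the class $\alpha$ is nef, so it contains a closed positive current.

For any $\psi\in\cP(z,0)$, the inequalities \eqref{E:ON} show that $T_\psi$ has mass less than $1/N$ on $\{\psi\ge-N\}$. These sets increase with $N$. Hence $T_\psi$ has no mass on $\{\psi>-\infty\}$, which is (ii).

Let $\psi_1,\psi_2\in\cP(z,0)$, and put $u=\psi_1-\psi_2\in W^{1,1}(X_y)$. The function $\psi=\log(e^{\psi_1}+e^{\psi_2})$ is $\theta_z$-psh, and
\begin{equation*}
\theta_z+dd^c\psi\ge\frac{e^u}{(1+e^u)^2}\,\im\,\partial u\wedge\bar\partial u .
\end{equation*}
For smooth functions this is a direct computation. The general case follows by mollifying the local potentials and using Fatou's lemma. By the previous paragraph the left side is singular with respect to Lebesgue measure. So $\partial u=0$ almost everywhere, and $u$ is constant. Thus $\alpha$ contains only one closed positive current $T$.

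If $T\ge a[C]$ for a curve $C$ and some $a>0$, then $0=\alpha^2\ge a\,\alpha\cdot C$, contrary to Lemma \ref{L:open}. So $T$ has zero generic Lelong number along every curve. Let $\nu$ be its Lelong number at a point, and let $\kappa$ be the blow-up of this point, with exceptional curve $E$. The positive current $\kappa^*T-\nu[E]$ also has zero generic Lelong number along every curve. On a surface this implies that its class is nef \cite{Boucksom}. Its square is $-\nu^2$, so $\nu=0$. This proves (i).

The Ricci-flat metrics in $\alpha+\ve h$ have bounded mass, so they converge weakly to $T$ by uniqueness. The function $\vp_{\alpha+\ve h}-\sup\vp_{\alpha+\ve h}$ belongs to $\cP(z,\ve)$. Since $z\in\cO_N'$ for all $N$, we obtain (iii). \qed

\begin{proof}[Proof of Corollary \ref{C:mixed}]
The lattice $\Lambda_0$ has rank at least $19$, and a curve satisfying \eqref{E:special} does not belong to $\Lambda_0\otimes\RR$. By Lemma \ref{L:open} and Proposition \ref{P:dense}, the fibers of Picard number $20$ are therefore dense. Such a fiber is projective and has $H^{1,1}(X_y,\RR)=N^1(X_y)$, so Theorem \ref{T:bound} gives (a) and (b). The other assertion is Theorem \ref{T:failure}.
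\end{proof}

\begin{remark}
Let $(S,\alpha)$ be as in Theorem \ref{T:failure} and let $M'$ be a Calabi-Yau manifold. The pull-back of $\alpha$ to $S\times M'$ is nef. It contains no closed positive current with bounded potentials, since such a current could be restricted to $S\times\{x\}$. So (a) and (b) fail in every dimension $n\ge2$. Our argument does not characterize, in terms of periods, the transcendental classes for which (b) holds.
\end{remark}

\section{Approximation by rational curves}\label{S:curves}

It remains to prove Proposition \ref{P:dense}. We begin with a fact about the K3 lattice.

\begin{lemma}\label{L:roots}
Let $\alpha\in\Lambda_\RR$ satisfy $\alpha^2=0$ and $\alpha\cdot h=1$. Then there are roots $\delta_k\in\Lambda$ with $\delta_k\cdot h\to+\infty$ and $\delta_k/(\delta_k\cdot h)\to\alpha$.
\end{lemma}

\begin{proof}
The projective quadric $\{a^2=0\}$ has a rational point, so its rational points are dense in its real points. By a diagonal argument we may assume that $\alpha$ is a positive multiple of a primitive vector $v\in\Lambda$. Since $\Lambda$ is even and unimodular, $v$ lies in a unimodular hyperbolic plane. The orthogonal complement of this plane is even and unimodular of signature $(2,18)$, so it contains a root $r$. Take $\delta_k=r+kv$.
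\end{proof}

Let $\delta$ be a root of type $(1,1)$ on $X_y$ with $d=\delta\cdot h>0$. Write
\begin{equation*}
\delta=d\,h+\sqrt{d^2+2}\;e,\qquad e\cdot h=0,\quad e^2=-1,
\end{equation*}
and put $a(\delta)=h+e\in\cZ_y$. Then
\begin{equation}\label{E:compute}
a(\delta)\cdot\delta=d-\sqrt{d^2+2}<0
\end{equation}
and
\begin{equation}\label{E:compute2}
h\cdot r_\delta(a(\delta))=1+d\bigl(d-\sqrt{d^2+2}\bigr)
=\frac12\bigl(\sqrt{d^2+2}-d\bigr)^2\le\frac1{2d^2}.
\end{equation}
Moreover $a(\delta)-\delta/d\to0$ as $d\to\infty$, locally uniformly in $y$.

\begin{proof}[Proof of Proposition \ref{P:dense}]
The points $(y_0,\alpha_0)\in\cZ^+$ with $\Pic(X_{y_0})=\Lambda_0$ are dense in $\cZ^+$, so it suffices to approximate such a point. Take roots $\delta_k$ for $\alpha_0$ from Lemma \ref{L:roots}. The holomorphic functions $\sigma(y)\cdot\delta_k/(\delta_k\cdot h)$ converge locally uniformly to $\sigma(y)\cdot\alpha_0$, which has a simple zero at $y_0$. By Hurwitz's theorem there are $y_k\to y_0$ with $\sigma(y_k)\cdot\delta_k=0$.

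The root $\delta_k$ is effective on $X_{y_k}$. By \eqref{E:compute}, one of the irreducible components $C_k$ of a divisor representing it satisfies
\begin{equation}\label{E:component}
a(\delta_k)\cdot C_k<0 .\end{equation}
The class $a(\delta_k)$ lies in the closure of the positive cone, so $C_k$ is a $(-2)$-curve. Note that $a(\delta_k)\to\alpha_0$.

We have $C_k\cdot h\to\infty$. Otherwise the classes $C_k$ are bounded along a subsequence, because $C_k^2=-2$ and $C_k$ has type $(1,1)$ on $X_{y_k}$. Some class $r$ then occurs infinitely often. It lies in $\Pic(X_{y_0})=\Lambda_0$, hence in $R$, and \eqref{E:component} gives $\alpha_0\cdot r\le0$. This contradicts $(y_0,\alpha_0)\in\cZ^+$.

Consequently every limit point $\alpha'$ of $C_k/(C_k\cdot h)$ lies in $\cZ_{y_0}$, and $\alpha'\cdot\alpha_0\le0$ by \eqref{E:component}. Two distinct points $h+e$ and $h+e'$ of $\cZ_{y_0}$ have product $1+e\cdot e'>0$. So $\alpha'=\alpha_0$, and
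\begin{equation*}
\frac{C_k}{C_k\cdot h}\to\alpha_0,
\qquad
\frac{\sigma'(y_k)\cdot C_k}{C_k\cdot h}\to\sigma'(y_0)\cdot\alpha_0\ne0 .
\end{equation*}
The points $(y_k,a(C_k))$ therefore converge to $(y_0,\alpha_0)$, and they lie in the open set $\cZ^+$ for large $k$. By \eqref{E:compute} and \eqref{E:compute2}, applied to $\delta=C_k$, they are $N$-special for large $k$.
\end{proof}

\end{document}
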